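\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tO}{\widetilde O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

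\begin{document}
\title{Concentration of Willmore spheres and tori along curves\\ in Riemannian 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{0.88\textwidth}
{\sc abstract}. Let $M$ be a closed 3-manifold. We prove that, for an open and dense set of the metrics whose scalar curvature changes sign, $M$ contains infinitely many smooth embedded Willmore spheres. If $M$ is orientable, every metric of positive scalar curvature admits infinitely many smooth immersed Willmore tori. These surfaces are not minimal, and no constraint or symmetry is imposed. They concentrate along periodic orbits of energy zero of Newton's equation $\ddot\gamma=\n\Scal(\gamma)$. The construction also shows that the bound $8\pi$ in the compactness theorem of Laurain and Mondino for small area-constrained Willmore spheres is sharp.

\bigskip
\centerline{{\bf AMS subject classification:} 49Q10, 53C21, 53C42, 35J60, 58E10.}
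\end{minipage}
\end{center}

\section{Introduction}

Let $(M,g)$ be a Riemannian 3-manifold and $\Sigma$ a closed surface immersed in it. If $H$ is the average of the principal curvatures, the Willmore energy of $\Sigma$ is
$$W(\Sigma):=\int_\Sigma H^2\,dvol .$$
Its critical points among surfaces of given area solve
\be\label{eq:W}
\Delta H+H|A^\circ|^2+H\Ric(\nu,\nu)=\lambda H
\ee
for some $\lambda\in\R$, where $\nu$ is a unit normal and $A^\circ$ is the trace-free second fundamental form. They are called \emph{area-constrained Willmore surfaces}, and they are also the area-constrained critical points of the Hawking mass. The solutions with $\lambda=0$ are the \emph{Willmore surfaces}. Minimal surfaces are the trivial examples.

In euclidean space there is a rich theory. It includes the classification of Willmore spheres \cite{Bry}, the existence of minimizers of every genus \cite{Sim,BK} and the proof of the Willmore conjecture \cite{MN}. In a curved space two basic questions are much less understood. Does a general closed 3-manifold contain non-minimal Willmore surfaces? On which sets can Willmore surfaces concentrate?

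Let us recall what is known. Mondino \cite{Mon} found Willmore spheres in perturbations of the euclidean metric. Kuwert, Mondino and Schygulla \cite{KMS} minimized $\int|A|^2$ and $\int(H^2+1)$ among spheres under curvature assumptions. Mondino and Rivi\`ere \cite{MR} obtained possibly branched solutions by minimizing in homotopy classes or with prescribed area. When the area is prescribed and small, so that $\lambda$ is free, spheres were constructed in \cite{LM2,LMS,IMM3} and tori in \cite{IMM1,IMM2}.

The unconstrained equation is more rigid at small scales. Improving on \cite{Mon,LM1,LM2}, Laurain and Mondino \cite{LaM} considered area-constrained Willmore spheres which shrink to a point $\bar p$ with
\be\label{eq:8pi}
\limsup W<8\pi .
\ee
They proved that these spheres become round after rescaling and that $\n\Scal(\bar p)=0$. If $\lambda=0$, then also $\Scal(\bar p)=0$. (See \cite{Hu,MM} for larger bounded energies.) A generic metric has no point satisfying both conditions, and hence no such Willmore spheres.

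We read the two conditions as saying that $\bar p$ is a constant solution, for $\lambda=0$, of the mechanical system
\be\label{eq:Newton}
\n_{\dot\gamma}\dot\gamma=\n\Scal(\gamma),\qquad \tfrac12|\dot\gamma|^2=\Scal(\gamma)-3\lambda .
\ee
The purpose of this paper is to show that Willmore surfaces also concentrate along \emph{periodic} solutions of \eqref{eq:Newton}. These exist on every nonempty compact regular energy level, and this leads to general existence theorems.

\begin{thm}\label{thm1}
Let $M$ be a closed connected 3-manifold. In the set of smooth metrics on $M$ whose scalar curvature changes sign there is an open and dense subset with the following property. For every large integer $N$, $(M,g)$ contains a smooth embedded Willmore sphere $\Sigma_N$ with $W(\Sigma_N)=4\pi N+O(1/N)$.
\end{thm}

\begin{thm}\label{thm2}
Let $(M,g)$ be any closed orientable 3-manifold with $\Scal>0$. For every large integer $N$, it contains a smooth immersed Willmore torus $\Sigma_N$ with $W(\Sigma_N)=4\pi N+O(1/N)$. The areas tend to zero and, up to subsequences, $\Sigma_N$ converges in Hausdorff distance to a closed geodesic of the metric $\Scal\cdot g$.
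\end{thm}

To our knowledge, in neither setting was a single non-minimal Willmore surface known to exist in this generality. Theorem \ref{thm1} needs some assumption on the curvature, because a hyperbolic manifold contains no Willmore sphere. Indeed such a sphere would lift to $\mathbb H^3$, where $W-\Area$ is conformally invariant and the conformal field $\n\cosh\dist(o,\cdot)$ strictly increases area.

Theorem \ref{thm1} follows from a more precise statement. A \emph{brake orbit} is a solution $\gamma:[0,T]\to M$ of \eqref{eq:Newton} whose velocity vanishes at $0$, at $T$ and nowhere in between. For $q\in\{\Scal=3\lambda\}$ let $\gamma_q$ be the solution starting from rest at $q$. We call $\gamma$ \emph{nondegenerate} if $(q,t)\mapsto\dot\gamma_q(t)$ has invertible differential at $(\gamma(0),T)$.

\begin{thm}\label{thm3}
Let $(M,g)$ be a Riemannian 3-manifold, let $\lambda\in\R$, and let $\gamma$ be a nondegenerate brake orbit. For every large $N$ there is a smooth immersed sphere $\Sigma_N$ solving \eqref{eq:W}, which is embedded if $\gamma$ is injective. As $N\to\infty$, $\Sigma_N$ converges to $\gamma$ in Hausdorff distance, its area tends to zero, and
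$$W(\Sigma_N)+\frac\lambda2\Area(\Sigma_N)=4\pi N-\frac{\pi}{6N}\Big(\int_\gamma\sqrt{\Scal-3\lambda}\,ds\Big)^2+o\Big(\frac1N\Big).$$
\end{thm}

Laurain and Mondino expected \eqref{eq:8pi} to be sharp for convergence to a round sphere, because two bubbles might form. Our last result confirms this for area-constrained spheres. Its hypothesis holds at any maximum point of $\Scal$ where the Hessian has distinct nonzero eigenvalues.

\begin{thm}\label{thm4}
Let $\bar p$ be a nondegenerate critical point of $\Scal$ at which $\n^2\Scal$ has at least two simple negative eigenvalues. For every small $s>0$ there is an embedded area-constrained Willmore sphere $\Sigma_s$ with
$$W(\Sigma_s)=8\pi-\tfrac{4\pi}{3}\Scal(\bar p)s^2+o(s^2),$$
such that $s^{-1}\exp_{\bar p}^{-1}\Sigma_s$ converges in Hausdorff distance to two externally tangent unit spheres.
\end{thm}

Let us describe the mechanism. Put
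$$\cE:=W+\tfrac\lambda2\Area,\qquad V:=\tfrac{2\pi}{3}(\Scal-3\lambda).$$
A small sphere of centre $x$ and radius $r$ has $\cE\approx4\pi-V(x)r^2$, so it tends to expand where $V>0$. In a chain of tangent spheres, neighbours therefore press against each other. The equilibria of such a chain are discrete geodesics of $Vg$, the Jacobi metric of \eqref{eq:Newton}. We show that a contact carrying a compressive force $\vp$, between spheres of radii $r$ and $r'$, can be replaced by a catenoidal neck of size $\delta$, where
$$\log(1/\delta)\approx\pi(r^{-1}+r'^{-1})/\vp .$$
In a chain of $N$ spheres the necks have size about $e^{-cN^2}$. The linearized equation for the position of a neck may be singular, so we solve the reduced equations by topological arguments. The argument used for Theorem \ref{thm2} does not prevent the two sheets of a neck from crossing, and we do not claim that the tori are embedded.

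Joining spheres by necks under balancing conditions is an idea of Kapouleas \cite{Kap}, for surfaces of constant mean curvature. In that setting Mazzeo and Pacard \cite{MP} obtained concentration along closed geodesics. The closest precedent of our construction is due to Butscher and Mazzeo \cite{BM}, who built chains of spheres balanced by $\n\Scal$ in axially symmetric manifolds. For bending energies, small catenoidal necks appear in \cite{FMRWZ,KL}, and biharmonic matching is used in \cite{BK}. The conservation laws we use are those of \cite{Riv,Ber}.

The paper is organized as follows. Section \ref{s:prel} constructs spheres subject to point forces, and chains of them. Section \ref{s:glue} inserts the necks and expands the reduced energy. Section \ref{s:proofs} solves the finite-dimensional problems and proves the theorems. The linearized operator on the catenoid is treated in Appendix \ref{app}.

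\section{Notation and preliminaries}\label{s:prel}

We denote by $\cW$ the left hand side of \eqref{eq:W} minus $\lambda H$, so that $\delta\cE(X)=\int\cW\la X,\nu\ra$. The euclidean operator with $\lambda=0$ is $\cW_0$. Estimates are uniform for bounded $\lambda$ and on compact subsets of $M$.

Points of $\R^3$ are written $(z,x_3)$, and $\rho=|z|$. The \emph{size} of a function $u(z)$ at radius $\rho$ is the $C^{4,1/2}$ norm of $\rho^{-1}u(\rho\,\cdot)$ on a fixed ring around the unit circle. Estimates for $\rho^3\cW$ are meant in the corresponding $C^{0,1/2}$ norm.

\subsection{Fluxes}\label{ss:flux}

Let $\Omega\subset\R^3$ be a compact surface and let $X$ generate a group of similarities. Since $H^2dvol$ is invariant, the first variation formula expresses $\int_\Omega\cW_0\la X,\nu\ra$ as a sum of integrals over the components of $\p\Omega$. These are the \emph{fluxes}.

Suppose that near one component $\Omega$ is a graph $x_3=u(z)$, $\rho\le1$, with $\|u\|_{C^3}\le s$. Up to terms of order four, $H^2dvol=\frac14(\Delta u)^2dz$. Writing $X=(X',X_3)$ and $v=X_3-X'\cdot\n u$, the flux is therefore
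\be\label{eq:flux}
\oint\Big[\tfrac12\big(v\,\p_\rho\Delta u-\Delta u\,\p_\rho v\big)-\tfrac14(\Delta u)^2\,X'\cdot\tfrac z\rho\Big]+O(s^3).
\ee
For horizontal translations and for the dilation $X=(z,x_3)$, the flux is even in $u$ and the error is $O(s^4)$.

We apply this to the biharmonic functions
\be\label{eq:model}
u=c+\delta\log\rho+(A+B\log\rho)\cdot z+\tfrac a2\rho^2\log\rho+\tfrac12S(z,z),
\ee
where $A,B\in\R^2$ and $S$ is a symmetric matrix. The leading part of \eqref{eq:flux} does not depend on the radius of the circle. We evaluate it at $\rho=1$, using $\Delta u=2B\cdot z/\rho^2+2a(1+\log\rho)+\tr S$:
\be\label{eq:table}
\begin{array}{ll}
\text{vertical translation:}&2\pi a,\\[2pt]
\text{rotation }(-x_3e,\ e\cdot z):&-2\pi B\cdot e,\\[2pt]
\text{horizontal translation }(e,0):&2\pi\,(SB-aA+\frac a2B)\cdot e,\\[2pt]
\text{dilation:}&\pi|B|^2+2\pi\big(ac-(2a+\frac12\tr S)\delta\big).
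\end{array}
\ee
For the graph $x_3=-u$ the first two values change sign and the last two do not.

\subsection{Small spheres subject to point forces}

Let $x\in M$, let $r>0$ be small, and let $\mathbb S$ be the unit sphere of $T_xM$. A small function $u$ on $\mathbb S$ defines the surface $\{\exp_x(r(1-u(p))p)\}$, which we orient by its inner normal $\nu$. Its energy $\cE_{x,r}(u)$ is smooth up to $r=0$, and differs from the euclidean Willmore energy by $O(r^2)$.

We mark one or two points $y_j=\exp_x(r(1-\sigma_j)p_j)$, with $p_j\in\mathbb S$ and $\sigma_j$ small. If there are two, we assume $|p_1+p_2|\le1/10$. Fix a nonnegative cutoff function supported in a thin band around the equator orthogonal to $p_1$, respectively to $p_1-p_2$. Let $\psi_0,\dots,\psi_3$ be its products with $1$ and with the coordinate functions. A \emph{bead} is a small solution $(u,f,\mu)$ of
\be\label{eq:bead}
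d\cE_{x,r}(u)=\sum_jf_j\,\delta_{p_j}+\sum_k\mu_k\psi_k,\qquad u(p_j)=\sigma_j,\qquad\int_{\mathbb S}\psi_ku=0 .
\ee

Let $q=19/10$. The map $d\cE_{x,r}$ is smooth from a neighbourhood of $0$ in $W^{3,q}$ to $W^{-1,q}$. At $r=0$, $u=0$ its linearization is $\frac12\Delta(\Delta+2)$, which is coercive on $\{u\in H^2:\int\psi_ku=0\}$. By the implicit function theorem, \eqref{eq:bead} has a unique small solution. It depends smoothly on the parameters, after a diffeomorphism of $\mathbb S$ moves the $p_j$ to fixed positions.

By coercivity, $\p f/\p\sigma$ is positive definite. We may therefore use the $f_j$ as parameters in place of the $\sigma_j$. We write $I$ for any element of the ideal of smooth functions of the parameters generated by $r^2$ and the $f_j$, and $I^2$ for any element of its square. Thus $u=I$ and $\sigma_j=I$. A bead is \emph{balanced} if $\mu=0$.

\begin{lem}\label{lem:bead}
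{\rm(i)} Take normal coordinates at $y_j$, with a unit of length $r_0$ comparable to $r$ and with $\p_3=\nu(y_j)$. Over a fixed disc the bead is the graph of
\be\label{eq:sing}
\tfrac a2\rho^2\log\rho+\tfrac12S(z,z)+O(\rho^3),
\ee
where the remainder has size $O(\rho^2)$. The coefficient $a$ is smooth in the parameters, and $S$ is H\"older continuous with exponent $1/3$, up to $r=0$.

{\rm(ii)} Set $\vp_j=2\pi a/r_0$. Then $r\vp_j=f_j(1+I)$, and the energy of the bead satisfies
\be\label{eq:dbead}
d\cE=\mu\cdot\Theta+\sum_j\vp_j\la\nu(y_j),dy_j\ra .
\ee
Here $\Theta_k$ is the integral against $\psi_k$ of the radial displacement of the surface, in the unit $r$. The forms $\Theta_k$, $dy_j/r$ are a coframe, uniformly equivalent to $dx/r$, $dr/r$, $dy_j/r$.

{\rm(iii)} We have $\cE=4\pi-V(x)r^2+I^2$, and the equation $\mu=0$ is equivalent to
\be\label{eq:bal}
\sum_jf_j=2V(x)r^2+I^2,\qquad\sum_jf_jp_j=r^3\n V(x)+I^2 .
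\ee
\end{lem}

\begin{proof}
Let $\bar u$ be the graph function at $y_j$. Since $W^{3,q}\subset C^{1,\alpha}$ with $\alpha=18/19$, rescaled interior estimates show that $\bar u$ has size $O(\rho^\alpha)$. The same holds with any number of derivatives.

The euclidean nonlinearity is at least cubic, the metric is euclidean up to $O(\rho^2)$, and $\cW$ is bounded on the smooth surface $\{x_3=0\}$. Hence $\Delta^2\bar u=O(\rho^{3\alpha-3})$ for $\rho>0$, and this function lies in $L^3$. A distribution in $W^{-1,q}$ supported at the origin is a multiple of the Dirac mass. So for some $a$ the function $\bar u-\frac a2\rho^2\log\rho$ is bounded in $W^{4,3}\subset C^3$. This gives \eqref{eq:sing}, and rescaled Schauder estimates give the size of the remainder.

Since $\n^2\bar u\in L^p$ for all finite $p$, the first variation is continuous on $W^{2,3/2}$ vector fields. In this topology, a $W^{3,q}$ field vanishing at $y_j$ is a limit of fields vanishing near $y_j$. The contribution of $y_j$ thus depends only on the value of the field there. It is the limit of the flux of a translation through small circles, which by \eqref{eq:flux} and \eqref{eq:table} is $\vp_j\nu(y_j)$. This proves \eqref{eq:dbead}.

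Varying only $\sigma_j$ and comparing with \eqref{eq:bead} gives $r\vp_j=f_j(1+I)$. In particular $a$ is smooth. The regular part of $\bar u$ is then Lipschitz in the parameters with values in $C^0$. It is bounded in $C^3$, so $S$ is H\"older continuous by interpolation. At $r=0$, $u=0$ the forms $\Theta_k$ are obtained from $(dr,dx)/r$ through a Gram matrix, so they complete the $dy_j/r$ to a coframe.

On the geodesic sphere, $H^2dvol=(1-\frac12r^2\Ric(p,p)+O(r^3))\,dvol_{\mathbb S}$. Moreover $\cE_{x,r}(0)$ is even in $r$. So $\cE_{x,r}(0)=4\pi-V(x)r^2+I^2$. As $d\cE_{x,r}(0)=I$ and $u=I$, the bead has the same expansion. By (ii), $\mu=0$ means that $\cE$ is critical in $(x,r)$ for fixed $y_j$. We have $\p\cE/\p\sigma_j=f_j$ and, for fixed $y_j$, $r\p_r\sigma_j=1-\sigma_j$ and $r\n_x\sigma_j=p_j$. This gives \eqref{eq:bal}.
\end{proof}

\subsection{Chains}

A \emph{chain} consists of $N$ beads, where beads $i$ and $i+1$ share a marked point $y_i$. It is \emph{closed} if $i\in\Z/N$. It is \emph{open} if the first and last beads have only one marked point. Chains are parametrized by $c=(x_i,r_i,y_i)$, and we let $F(c)$ be the sum of the energies of the beads. At $y_i$, the signs $+$ and $-$ refer to beads $i+1$ and $i$. By \eqref{eq:dbead},
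\be\label{eq:dF}
dF=\sum_i\mu_i\cdot\Theta_i+\sum_i\la\vp_i^+\nu_i^++\vp_i^-\nu_i^-,dy_i\ra .
\ee

We consider families of chains indexed by a number $L\to\infty$, and set
$$\ve:=e^{-L}.$$
The symbol $\tO(k)$ denotes a quantity bounded by $L^Ck$ for some constant $C$. A family is \emph{admissible} if, uniformly in $i$:
\begin{itemize}
\item[(a)] $N=o(L)$, $L^{-C}\le r_i=o(1)$, $C^{-1}\le r_i/r_{i+1}\le C$, and $p_1+p_2=o(1)$ on each bead with two marked points;
\item[(b)] $\vp_i^\pm>0$, and $\ell_i:=\pi(r_i^{-1}+r_{i+1}^{-1})/\vp_i^+$ satisfies $1.05-o(1)\le\ell_i/L\le1.35+o(1)$;
\item[(c)] $|dF|=\tO(\ve^{1/6})$.
\end{itemize}
Then $f_j=O(1/L)$, so the rescaled beads tend to round spheres. The derivatives of $F$ and $\Theta$ of any fixed order are $\tO(1)$.

Let $\cT$ be the set of \emph{tangent} chains, those with $\nu_i^+=-\nu_i^-=:n_i$ for all $i$. Given $t\in\cT$ and $\eta_i\in n_i^\perp$, consider the tangent vector at $t$ with $\Theta_i=0$ and $dy_i=r_i\eta_i$. Let $c(t,\eta)$ be its image under the exponential map of the product metric on the parameters.

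\begin{lem}\label{lem:tub}
Near an admissible chain, $\cT$ is a submanifold and $(t,\eta)\mapsto c(t,\eta)$ is a diffeomorphism. The derivatives of this map and of its inverse are $\tO(1)$. Admissible chains have $\eta=\tO(\ve^{1/6})$. Let $\Pi$ be the projection $c(t,\eta)\mapsto t$, and let $R$ be any $C^1$ function on $\cT$. Then an admissible critical point of $F+R\circ\Pi$ lies in $\cT$ and is critical for $F|_\cT+R$.
\end{lem}

\begin{proof}
On a round bead without forces, a variation with $\Theta=0$ which moves the marked points tangentially leaves the surface unchanged to first order. By continuity, the variation in the direction $\eta$ satisfies
\be\label{eq:nudot}
\dot\nu_i^-=-\eta_i+o(\max|\eta_j|),\qquad\dot\nu_i^+=-\frac{r_i}{r_{i+1}}\eta_i+o(\max|\eta_j|).
\ee
So the differential of $(\nu_i^++\nu_i^-)_i$ in these directions is uniformly invertible. By (b), (c) and \eqref{eq:dF}, $\nu_i^++\nu_i^-=\tO(\ve^{1/6})$. The inverse function theorem gives the first three assertions.

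By \eqref{eq:dF}, $\p_\eta F=0$ at $\eta=0$. There the derivative of $\p_{\eta_i}F$ in the direction $\eta$ is $r_i\vp_i^+(\dot\nu_i^++\dot\nu_i^-)+\tO(\ve^{1/6})|\eta|$. Hence $\p^2_\eta F$ has inverse $\tO(1)$, and $\eta=0$ is the only zero of $\p_\eta F$ with $\eta=\tO(\ve^{1/6})$. Since $R\circ\Pi$ does not depend on $\eta$, the last assertion follows.
\end{proof}

\section{The gluing analysis}\label{s:glue}

In this section $t\in\cT$ is admissible and $L$ is large. To each contact point we attach the parameters
\be\label{eq:box}
\zeta_i=(\eta_i,\omega_i)\in n_i^\perp\times n_i^\perp,\quad|\zeta_i|\le\zeta_*:=\ve^{0.51},\qquad\delta_i=e^{-L_i},\quad L\le L_i\le1.4L .
\ee
They describe the position, the tilt and the size of the neck. We set $\rho_*:=\ve^{1/2}$, and often drop the index $i$.

\subsection{Approximate solutions}

Take the beads of the chain $c(t,\eta)$. At $y_i$ use normal coordinates with unit $r_i$. The plane $\{x_3=0\}$ is obtained from $n_i^\perp$ by parallel transport, and is then tilted into the graph of $\omega\cdot z$.

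Fix a small $\rho_0>0$. By \eqref{eq:sing} and \eqref{eq:nudot}, for $\delta\le\rho\le2\rho_0$ the two beads are graphs $x_3=\pm u_\pm(z)$ with
\begin{gather}
u_\pm=m_\pm\cdot z+u^0_\pm,\qquad u_\pm^0=\tfrac{a_\pm}2\rho^2\log\rho+\tfrac12S_\pm(z,z)+O(\rho^3)+\tO(\ve\rho^2),\label{eq:upm}\\
b_\pm:=\tfrac12\tr S_\pm,\qquad S_\pm=b_\pm\Id+o(1),\qquad m_\pm=b_\pm\eta\mp\omega+o(\zeta_*).\label{eq:m}
\end{gather}
Here $b_-=1+o(1)$ and $b_+=r_i/r_{i+1}+o(1)$. The last error in \eqref{eq:upm} comes from rotating the coordinates by an angle $O(\zeta_*)$. Put $a=\frac12(a_++a_-)$. Then $2a\ell_i=b_++b_-+o(1)$, and therefore
\be\label{eq:h}
h:=b_++b_-+4a-2a\log(2/\delta)=(b_++b_-)(1-L_i/\ell_i)+o(1).
\ee

The catenoid with waist radius $\delta$ is the union of the graphs of $\pm c_\delta$, where
$$c_\delta=\delta\,\mathrm{arccosh}(\rho/\delta)=\delta\log(2\rho/\delta)+O(\delta^3/\rho^2).$$
Let $\chi_{in}$ be a fixed function of $\rho/\delta$, equal to $0$ for $\rho\le2\delta$ and to $1$ for $\rho\ge3\delta$. Let $\chi_{out}$ equal $1$ for $\rho\le\rho_0$ and $0$ for $\rho\ge2\rho_0$. We replace the two caps by the graphs $x_3=\pm U_\pm$ over $\delta\le\rho\le2\rho_0$, where
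$$U_\pm:=\chi_{out}\,c_\delta+\chi_{in}\Big(u_\pm+\chi_{out}\,\frac{\log\rho}{L_i}\,m_\pm\cdot z\Big).$$
This gives a smooth closed immersed surface $\Sigma_0$. It is a sphere if the chain is open, and a torus if the chain is closed and $M$ is orientable. The part $\{\rho\le2\delta\}$ of a neck is its \emph{waist}.

\begin{lem}\label{lem:error}
On each neck,
$$\rho^3|\cW(\Sigma_0)|\le C\frac{\zeta_*}{L}\Big(\rho\log\frac1\rho+\frac\delta\rho\log\frac{2\rho}\delta\Big)+\tO(\ve).$$
\end{lem}

\begin{proof}
For $\rho\ge\rho_*$ we linearize at the exact solution $u_\pm$. In rescaled variables the linearized operator is $\frac12\Delta^2+O(\rho)$. The perturbation $c_\delta$ has size $\tO(\delta/\rho)$ and is biharmonic up to a term of size $O(\delta^3/\rho^3)$. The perturbation $L_i^{-1}\log\rho\;m_\pm\cdot z$ is biharmonic and has size at most $C\zeta_*L^{-1}\log(1/\rho)$. The quadratic remainder is $\tO(\ve)$.

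For $\rho\le\rho_*$ the rescaled metric is euclidean up to $O(\ve)$, and we linearize at the catenoid. For $\rho\ge2\delta$ the linearized operator is $\frac12\Delta^2+O(\delta/\rho)$. The perturbation $u^0_\pm$ has size $O(\rho)$ and is biharmonic up to a term of size $\tO(\ve)$. The perturbation $L_i^{-1}\log(\rho/\delta)\,m_\pm\cdot z$ is biharmonic and has size at most $C\zeta_*L^{-1}\log(2\rho/\delta)$. The quadratic remainder is again $\tO(\ve)$.

Where a cutoff function varies, the whole perturbation has size $O(\zeta_*/L)+\tO(\ve)$.
\end{proof}

\subsection{Solving the equation up to finitely many multipliers}\label{ss:solve}

Choose a vector field $Z$ near $\Sigma_0$, pointing to its inner side, as follows. Outside the necks it is the inward radial field of the bead. For $3\delta\le\rho\le\rho_0$ it is $\pm\p_3$. On the waist it is the unit field along the normal lines of the catenoid. In between we interpolate with fixed cutoff functions. Let $\Sigma_w$ be obtained by moving $\Sigma_0$ along $Z$ for time $w$.

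Let $\cH$ be the space of $H^2$ functions on $\Sigma_0$ which satisfy two sets of conditions. On each bead, they are orthogonal to $\psi_0,\dots,\psi_3$. On each waist, rescaled to unit size, they satisfy the six conditions of Lemma \ref{lem:cat}. We define $\|v\|^2$ as the sum of:
\begin{itemize}
\item the squared $H^2$ norms on the beads outside $\{\rho<\rho_0/2\}$, in the unit $r_i$;
\item the integrals of $|\n^2v|^2dz$ over the sheets $\{3\delta<\rho<\rho_0\}$;
\item the squared $H^2$ norms on the regions $\{\rho<4\delta\}$, in the unit $\delta$.
\end{itemize}
Let $\|v\|_i^2$ be the part coming from neck $i$ and its two beads.

By the Poincar\'e inequality, the means of $\n v$ on two consecutive dyadic rings differ by at most $C\|\n^2v\|_{L^2}$, the norm being taken on these rings. We sum from either end of a sheet, and then integrate outwards from the waist. This gives, on the dyadic ring of radius $\rho$,
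\be\label{eq:hardy}
\text{mean of }\big(|\n v|^2+\rho^{-2}v^2\big)\le C\Big(1+\min\Big\{\log\frac1\rho,\log\frac\rho\delta\Big\}\Big)\|v\|_i^2 .
\ee

\begin{lem}\label{lem:coer}
The second variation $Q$ of $w\mapsto\cE(\Sigma_w)$ at $w=0$ satisfies $Q(v)\ge c\|v\|^2$ on $\cH$, with $c>0$ independent of $L$.
\end{lem}

\begin{proof}
On each sheet consider the rings $\{2^j\rho_*<\rho<2^{j+1}\rho_*\}$ for $0\le j\le\log L$. On one of them $\int|\n^2v|^2\le\|v\|_i^2/\log L$. Let $l$ be the best affine approximation of $v$ there.

Interpolating between $v$ and $l$ across these rings, we obtain two kinds of functions. On each whole bead we get a function equal to $v$ outside the rings and to $l$ inside. On each complete euclidean catenoid we get a function equal to $v$ inside the rings and to $l$ outside.

Up to $o(\|v\|^2)$, $Q(v)$ is the sum of the second variations of the beads and of the catenoids on these functions. Indeed there are three errors.
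\begin{itemize}
\item The rings contribute $o(\|v\|^2)$, by their choice.
\item On the outer side of a ring $\Sigma_0$ differs from the bead, and on the inner side from the catenoid, by a term of size $\tO(\ve^{1/2})$. By \eqref{eq:hardy} this contributes $\tO(\ve^{1/2})\|v\|^2$.
\item On the affine parts the integrand is at most $C(\log\rho)^2(l^2+|\n l|^2)$ for a bead, and $C\delta^2\rho^{-4}|\n l|^2$ for a catenoid. They contribute $\tO(\ve)\|v\|^2$.
\end{itemize}
The beads tend to round spheres in $W^{3,q}$, so their second variations converge as quadratic forms on $H^2$. They are thus uniformly coercive under the four constraints. The catenoids are coercive by Lemma \ref{lem:cat}. Adding these inequalities proves the lemma.
\end{proof}

\begin{lem}\label{lem:solve}
There is $w\in\cH$, of size $\tO(\zeta_*)$ everywhere and depending smoothly on $(t,\zeta,\delta)$, at which the differential of $w\mapsto\cE(\Sigma_w)$ vanishes on $\cH$. For $4\delta\le\rho\le\rho_0/2$, the sheets of $\Sigma_w$ are the graphs $x_3=\pm(U_\pm+w)$, and
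\be\label{eq:profile}
U_\pm+w=c_\delta+(A_\pm+B_\pm\log\rho)\cdot z+u_\pm^0+\text{a term of size }\tO\big(\ve+\ve^{1/2}(\rho+\delta/\rho)\big).
\ee
The vectors $A_\pm,B_\pm$ are continuous in the parameters and satisfy
\be\label{eq:AB}
A_\pm=m_\pm+o(\zeta_*),\qquad L_iB_\pm=m_\pm+o(\zeta_*).
\ee
\end{lem}

\begin{proof}
Extend $\rho$ by a constant outside the necks. By \eqref{eq:hardy}, a right hand side which is $O(\rho^{-3})$ defines a functional of norm $\tO(1)$ on $\cH$. Lemma \ref{lem:coer} and the Lax--Milgram theorem give a solution $v$ of the linearized problem with $\|v\|=\tO(1)$. Testing with fixed functions shows that its multipliers are $\tO(1)$. By \eqref{eq:hardy} and rescaled Schauder estimates, $v$ has size $\tO(1)$.

In the rescaled H\"older norms, the nonlinear terms obey a quadratic estimate with uniform constants. By Lemma \ref{lem:error} and the contraction principle there is a unique small solution $w$, and it has size $\tO(\zeta_*)$. It is smooth by elliptic regularity, and it depends smoothly on the parameters by the implicit function theorem.

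Lemma \ref{lem:error} and \eqref{eq:hardy} bound the first variation of $\Sigma_0$ on $v\in\cH$ by $(C\zeta_*/L+\tO(\ve))\sum_i\|v\|_i$. We test the equation with $w$ and use $N=o(L)$. This gives the sharper estimate
\be\label{eq:wE}
\|w\|\le C\sqrt N\,\zeta_*/L+\tO(\ve)=o(\zeta_*/\sqrt L).
\ee

On a sheet $\cW(\Sigma_w)=0$, so Lemma \ref{lem:error} gives $\rho^3\Delta^2w=\tO(k)$, where $k=\ve+\ve^{1/2}(\rho+\delta/\rho)$. Cutting off $w$ at the two ends of the sheet preserves this bound. On the $j$-th Fourier mode of $w/\rho$, the operator has constant coefficients in $\tau=\log\rho$, with characteristic roots $\pm1\pm j$.

For $|j|\ne1$ the roots are nonzero integers. The Green kernel on these modes decays like $(1+|\tau|)e^{-|\tau|}$, so their sum has size $\tO(k)$. For $|j|=1$ the operator is $\p_\tau^2(\p_\tau^2-4)$, so the second derivative of this mode is $\tO(k)$. Integrating twice from $\rho_*$, we find $w=(A'+B'\log\rho)\cdot z$ up to a term of size $\tO(k)$.

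Integrating $|\n^2w|^2$ over $\{\ve^{3/4}<\rho<\ve^{1/4}\}$ gives $\sqrt L\,|B'|\le C\|w\|+\tO(\ve^{3/4})$. Estimate \eqref{eq:hardy} at $\rho_*$ gives $|A'+B'\log\rho_*|\le C\sqrt L\|w\|+\tO(\ve)$. By \eqref{eq:wE}, both $LB'$ and $A'$ are $o(\zeta_*)$. We set $A_\pm=m_\pm+A'$ and $B_\pm=m_\pm/L_i+B'$.
\end{proof}

\subsection{Expansion of the reduced energy}

Define $E(t,\zeta,\delta):=\cE(\Sigma_w)$ and $R:=E-F(t)$. Derivatives in $t$ are taken in any trivialization of the planes $n_i^\perp$ whose derivative is $\tO(1)$.

\begin{pro}\label{pro:E}
{\rm(i)} At a critical point of $E$, the surface $\Sigma_w$ solves \eqref{eq:W}.

{\rm(ii)} $|R|+|d_tR|=\tO(\ve^{1/2})$.

{\rm(iii)} At each neck,
\begin{align}
\p_\omega E&=-2\pi(B_+-B_-)+\tO(\ve),\label{eq:Eom}\\
\delta\,\p_\delta E&=\pi(|B_+|^2+|B_-|^2)-2\pi\delta h+\tO(\ve^{3/2}),\label{eq:Ede}\\
\p_\eta E&=2\pi\sum_\pm\big(S_\pm B_\pm-aA_\pm+\tfrac a2B_\pm\big)+\tO\big(\ve+\ve^{1/2}|dF(t)|\big),\label{eq:Eeta}
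\end{align}
and moreover
\be\label{eq:conf}
\sum_\pm\Big(A_\pm-\big(\log\tfrac2\delta-\tfrac12\big)B_\pm\Big)=\tO(\ve+|\p_\omega E|).
\ee

{\rm(iv)} If $\p_\omega E=0$ and $|B_+|\le L^{-2}\delta^{1/2}$ at a neck, then its two sheets are disjoint.
\end{pro}

\begin{proof}
\emph{Step a: the forces on a waist.} The function $\cW(\Sigma_w)$ is supported in the bands and in the waists, where it is given by the multipliers of the constraints. For a vector field $X$ put $\cP(X)=\int_{\rm waist}\cW\la X,\nu\ra$. We may extend this integral to $\{\rho\le\rho_*\}$.

Let $\mathrm{II}$ be the euclidean second fundamental form. In normal coordinates, the integrand differs from its euclidean counterpart by at most
$$C|X|\big(1+|\mathrm{II}|+\rho|\n\mathrm{II}|+\rho^2|\n^2\mathrm{II}|\big)=|X|\,\tO\big(\delta\rho^{-2}+\ve^{1/2}\rho^{-1}\big).$$
This integrates to $\tO(\ve)\sup|X|$.

The euclidean integral is the sum of two fluxes. After rescaling by $\rho_*^{-1}$, the functions \eqref{eq:profile} are $\tO(\ve^{1/2})$ near the unit circle. Up to $\tO(\ve)$ they are rescalings of functions \eqref{eq:model} with $c=\delta\log(2/\delta)$. So \eqref{eq:table} computes $\cP$ with the following errors: $\tO(\ve^{1/2})$ for the vertical translation, $\tO(\ve)$ for the rotations and the horizontal translations, and $\tO(\ve^{3/2})$ for the dilation.

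Let $\mu'$ be the norm of the six multipliers of the waist, in the unit $\delta$. The Gram matrix in Lemma \ref{lem:cat} is invertible, so
\be\label{eq:mult}
\mu'\le C\big(\delta|\cP(\text{translations})|+|\cP(\text{rotations})|+|\cP(\text{dilation})|\big)=\tO(\ve^{1/2}).
\ee
The rotation about the axis is tangent to the catenoid. For this field, and for fields vanishing to second order at the origin, $\cP=\tO(\ve^{1/2})\mu'$.

\emph{Step b: the derivatives of $E$.} When the parameters vary, the rescaled chart of a waist moves with some velocity $X_i$. Up to second order terms, $X_i$ generates a similarity. In this chart the constraints are fixed. The derivative of $w$ therefore satisfies them, and it does not contribute to $dE$. In the bands we use $\int\psi_k\dot w=-\int\dot\psi_kw$. Hence
\be\label{eq:dE}
dE=\sum_i\tilde\mu_i\cdot\widetilde\Theta_i+\sum_i\cP_i(X_i),
\ee
where $\tilde\mu_i$ and $\widetilde\Theta_i$ differ from $\mu_i$ and $\Theta_i$ by $\tO(\ve^{1/2})$.

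A variation of $\omega_i$ or of $\delta_i$ rotates or dilates one waist, and fixes the other waists and the beads. This gives \eqref{eq:Eom} and \eqref{eq:Ede}.

Consider a variation of $\eta_i$. Up to $\tO(\ve^{1/2})$, it has $\widetilde\Theta=0$, it translates the $i$-th waist horizontally, and it neither translates the other waists nor rotates any of them. Dilations contribute $\tO(\ve)$. By \eqref{eq:dF}, the $\tilde\mu_j$ and the differences $a_+-a_-$ are $\tO(|dF(t)|+\ve^{1/2})$. This gives \eqref{eq:Eeta}.

Comparing \eqref{eq:dE} with \eqref{eq:dF} bounds $d_tR$. Outside the regions $\{\rho\le\rho_*\}$, the surface differs from the beads by a term of size $\tO(\ve^{1/2})$. Inside them, both the surface and the beads have energy $\tO(\ve)$. This bounds $R$ and proves (ii).

Suppose $dE=0$. The equations for $\omega_i$ and $\delta_i$, with \eqref{eq:mult}, give $\mu_i'\le C\delta_i|\cP_i(\text{translations})|$. By \eqref{eq:dE}, the covector $\sum\tilde\mu_i\cdot\widetilde\Theta_i+\sum\cP_i(dy_i)$ is then $\tO(\ve)$ times its largest coefficient. As $(\widetilde\Theta,dy)$ is a coframe with bounds $\tO(1)$, all the coefficients vanish. So all the multipliers vanish, which proves (i).

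\emph{Step c: proof of \eqref{eq:conf}.} On $\{\rho\le\rho_*\}$, the surface is a graph of size $\tO(\ve^{1/2})$ over the catenoid. Let $v$ be the normal part of the displacement and $J$ the Jacobi operator. Then $\frac12J^2v=\cW+\tO(\ve)\rho^{-3}$.

Fix $e\in\R^2$, and let $v_0$ be the normal part of the conformal field $\delta^{-1}(2(e\cdot z)x-|x|^2e)$. By conformal invariance, $J^2v_0=0$. On both sheets $v_0$ corresponds to the graph function $(2\log(2\rho/\delta)-1)\,e\cdot z+\tO(\delta^2/\rho)$.

We apply Green's formula to $v$ and $v_0$. By \eqref{eq:mult}, the interior term is $\tO(\ve+|\p_\omega E|)$. In the boundary term we may replace $J$ by $\Delta$, at a cost of $\tO(\ve)$, and then only the first Fourier mode contributes. For two functions $(A_j+B_j\log\rho)\cdot z$, the boundary form of $\Delta^2$ equals $4\pi(A_1\cdot B_2-A_2\cdot B_1)$. This gives \eqref{eq:conf}.

\emph{Step d: proof of {\rm(iv)}.} For $\rho\le4\delta$ the surface is close to the catenoid. For $\rho\ge\rho_0/2$ it is close to two tangent round spheres. In between we use \eqref{eq:profile}, \eqref{eq:Eom}, \eqref{eq:conf} and $\delta^{1/2}\ge\ve^{0.7}$. They show that the vertical distance between the sheets is
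$$2c_\delta+\tfrac12(b_++b_-)\rho^2\Big(1+\frac{\log\rho}{\ell_i}+O(\rho)\Big)+o(\delta+\rho^2).$$
We have $c_\delta\ge\delta$. For $\rho\le\delta^{2/3}$ the middle term is $o(\delta)$. For $\rho\ge\delta^{2/3}$ we have $|\log\rho|\le0.9\,\ell_i$, so the middle term is at least $c\rho^2$ if $\rho_0$ is small. The distance is therefore positive.
\end{proof}

\subsection{Desingularization of nondegenerate chains}

An open chain is \emph{separated} if $\dist(x_i,x_j)\ge(1+c)(r_i+r_j)$ whenever $|i-j|\ge2$, for a fixed $c>0$.

\begin{pro}\label{pro:nondeg}
Let $c_0$ be an admissible open chain with $dF(c_0)=0$ and $(d^2F(c_0))^{-1}=\tO(1)$. For large $L$, the function $E$ has a critical point with $t=c_0+\tO(\ve^{0.4})$. The corresponding sphere solves \eqref{eq:W}, and it is embedded if $c_0$ is separated.
\end{pro}

\begin{proof}
At each neck put $K=S_++S_--(b_++b_-+2a)\Id$, and let $K_0$ be its value at $c_0$. Since $K_0$ has two eigenvalues, we can choose $s_i^2\in\{L^{-4},L^{-5},L^{-6}\}$ with $(s_i^2+K_0)^{-1}=\tO(1)$.

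Our unknowns range over a product of balls and intervals. They are a chain $c$ with $|c-c_0|\le\ve^{0.4}$, the parameters $\zeta_i$, the numbers $L_i\in[1.04L,1.4L]$, and auxiliary vectors $\beta_i\in\R^2$ with $|\beta_i|\le s_i$. With $t=\Pi(c)$, we solve at all necks
\be\label{eq:system}
d_c(F+R\circ\Pi)=0,\qquad(\p_\omega E,\ B_+-\delta^{1/2}\beta)=0,\qquad\p_\delta E=0,\qquad\p_\eta E=0 .
\ee
Where the second equation holds, Proposition \ref{pro:E}(iii) gives
$$\frac{\p_\delta E}{2\pi}=|\beta|^2-h+\tO(\ve^{0.1}),\qquad\frac{\p_\eta E}{2\pi\delta^{1/2}}=(h+K)\beta+\tO(\ve^{0.2}).$$
Moreover $K-K_0=\tO(\ve^{0.1})$ by Lemma \ref{lem:bead}(i). So the last two equations of \eqref{eq:system} can be rewritten as
\be\label{eq:system2}
|\beta|^2-h=e_1,\qquad(|\beta|^2+K_0)\beta=e_2 .
\ee
Here $e_1,e_2$ are continuous functions of all the unknowns, and they are $\tO(\ve^{0.1})$ where the second equation holds. Truncating them at norm $\ve^{0.05}$ does not change the set of solutions.

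We now look at each equation on the boundary of its own factor.
\begin{itemize}
\item For $|c-c_0|=\ve^{0.4}$, the first equation is dominated by $d^2F(c_0)(c-c_0)$, by Proposition \ref{pro:E}(ii).
\item For $|\zeta_i|=\zeta_*$, the second is dominated by $L_i^{-1}(-2\pi(m_+-m_-),m_+)$ with $m_\pm=b_\pm\eta\mp\omega$. This uses \eqref{eq:AB} and $\delta^{1/2}\le\ve^{0.52}$. It is an invertible linear function of $\zeta_i$.
\item At the two endpoints of the interval of $L_i$, the values of $h$ have opposite signs and are bounded away from zero, by \eqref{eq:h}.
\item For $|\beta_i|=s_i$, the last equation of \eqref{eq:system2} is dominated by $(s_i^2+K_0)\beta_i$.
\end{itemize}
The Brouwer degree of the system is therefore $\pm1$, and a solution exists. By Lemma \ref{lem:tub} it is a critical point of $E$. Since $|B_+|\le L^{-2}\delta^{1/2}$, Proposition \ref{pro:E}(iv) applies. Consecutive beads could only meet in their common neck, so the surface is embedded if $c_0$ is separated.
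\end{proof}

\section{The proof of the main theorems}\label{s:proofs}

\subsection{Proof of Theorem \ref{thm3}}

We construct a chain satisfying the hypotheses of Proposition \ref{pro:nondeg}, by shooting from the two ends of $\gamma$. Recall that in $\{V>0\}$ the solutions of \eqref{eq:Newton} are reparametrized geodesics of $Vg$.

\emph{Step a: from one contact point to the next.} Let $V=V(y)>0$, let $e$ be a unit vector at $y$, and let $\vp>0$. Put
$$\theta=\vp/V^2,\qquad\kappa=\vp^2/V=\theta^2V^3 .$$
We seek a balanced bead with first marked point $y$, and with inner normal $e$ and force $\vp$ there. Write $r=\theta V\hat r$ and $f_2=\hat ff_1$. Then $I$ is $\theta^2V^2$ times a smooth function. After division by $f_1$ and parallel transport, \eqref{eq:bal} reads
\be\label{eq:step}
1+\hat f=2\hat r\big(1+\theta\hat r\la\n V,e\ra\big)+\theta^2V\,O(1),\qquad\hat fp_2=e+\theta\hat r^2\n V+\theta^2V\,O(1).
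\ee
In this step $O(1)$ denotes functions which are smooth up to $\theta=0$ and up to $V=0$.

For $\theta=0$ there is the nondegenerate solution $\hat r=\hat f=1$, $p_2=e$. For $V=0$ and $e=\n V/|\n V|$, put $s=\theta|\n V|$. Then there is the nondegenerate solution
$$p_2=e,\qquad s\hat r^2+2\hat r=2\quad(\hat r>0),\qquad\hat f=1+s\hat r^2 .$$
Near these two sets we obtain a smooth map $(y,e,\theta)\mapsto(y',e',\theta')$. It records the second marked point, the outer normal there, and the force there. For small $\theta$,
\be\label{eq:euler}
\begin{aligned}
y'&=\exp_y\big(2\theta Ve+\theta^2V\,O(1)\big),&e'&=e+\theta\big(\n V-\la\n V,e\ra e\big)+\theta^2O(1),\\
\log\kappa'&=\log\kappa+\theta^2O(1),&\log\theta'&=\log\theta-3\theta\la\n V,e\ra+\theta^2O(1).
\end{aligned}
\ee
Where $V$ is bounded below, this is an Euler scheme with step $2\sqrt\kappa$ for the geodesic flow of $Vg$.

\emph{Step b: the first beads.} Consider a bead with one marked point $y$, where $V=V(y)$ is small. Put $r=V\hat r$ and $f_1=V^3\hat f$, and divide \eqref{eq:bal} by $V^3$. At $V=0$ we get
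$$\hat f=2\hat r^2(1-\hat r\la\n V,p_1\ra),\qquad\hat fp_1=\hat r^3\n V .$$
This has the nondegenerate solution $p_1=\n V/|\n V|$, $\hat r|\n V|=2/3$. So balanced end beads provide initial data $(y,e(y),\theta(y))$ which are smooth up to $V=0$. There $e=\n V/|\n V|$ and $s=4/9$.

The set $\{V=0,\ e=\n V/|\n V|\}$ is invariant under the map of Step a. On it,
$$s'=\frac{s(1+s\hat r^2)}{(1+2s\hat r)^2},\qquad\frac{\kappa'}{\kappa}=1-\frac{s^3\hat r^5}{2(1+2s\hat r)},\qquad\frac{\kappa\ell}{\pi}=1+\frac{\sqrt{1+2s}+\sqrt{1-2s}}2 .$$
In the last formula, $\ell$ is the number in condition (b). We used that the beads after and before a contact point have radii $2\theta V/(1+\sqrt{1\pm2s})$.

For $s\le4/9$ we have $0.8\le\hat r\le1$, and so $1/s'\ge1/s+1.6$. Hence $\frac12\sum s_i^3\le0.075$. The ratio $\kappa_i/\kappa_1$ therefore decreases to a universal limit which is at least $0.925$. Also $1.85\le\kappa\ell/\pi\le2$. Consequently, in this limit, the numbers $\ell_i$ differ by a factor less than $1.17$.

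\emph{Step c: convergence of half chains.} Use collar coordinates $(q,V)$ near $\gamma(0)$, with $q\in\{V=0\}$. Start with an end bead at $y_1=(q,kn^{-2/3})$, where $k$ ranges in a compact subset of $(0,\infty)$, and iterate up to the contact point $y_n$. Let $z$ be the component of $e$ orthogonal to $\n V$.

Fix $i_0$ large and $v_0$ small. As $n\to\infty$, the first $i_0$ steps converge to those of Step b. For $i\ge i_0$, and as long as $V_i\le v_0$, \eqref{eq:euler} and the invariance of $\{V=0,z=0\}$ give
$$V_{i+1}\ge(1+c\theta_i)V_i,\qquad\theta_{i+1}\le\theta_i-c\theta_i^2,\qquad|z_{i+1}|\le(1-c\theta_i)|z_i|+C\theta_iV_i .$$
By induction $|z_i|\le CV_i$. Moreover $\sum\theta_iV_i\le Cv_0$ and $\sum_{i\ge j}\theta_i^2\le C\theta_j$.

It follows that the chain leaves $\{V\le v_0\}$ after at most $Cv_0^{3/2}n$ steps, at distance at most $Cv_0$ from $q$. From there on, the Euler scheme converges to a solution of \eqref{eq:Newton} whose initial position and velocity are within $C\sqrt{v_0}$ of $(q,0)$. By Step b and the bound on $\sum\theta_i^2$,
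$$2n\sqrt{\kappa_n}\to\tau:=C_0k^{3/2}/|\n V(q)|$$
for a universal $C_0>0$. We use $(q,\tau)$ as parameters, near $(\gamma(0),\frac12|\gamma|_V)$, where $|\gamma|_V$ is the length of $\gamma$ in $Vg$. Let $\Gamma_q$ be $\gamma_q$ parametrized by $Vg$-arclength. Since $v_0$ is arbitrarily small, we conclude that
\be\label{eq:half}
\big(y_n,\ 2n\sqrt{\kappa_n/V_n}\;e_n\big)\to\big(\Gamma_q(\tau),\ \tau\dot\Gamma_q(\tau)\big)\quad\text{uniformly in }(q,\tau).
\ee

We claim that the convergence holds in $C^1$. It suffices to bound two derivatives uniformly. In $\{V\le v_0\}$ use the coordinates $\xi_1=(q,\log\kappa)$ and $\xi_2=(z,\log\theta)$. Put $\epsilon_i=\theta_iV_i+\theta_i^2$, so that $\sum\epsilon_i\le C$. By \eqref{eq:euler}, the Jacobian of one step is
$$\begin{pmatrix}\Id&0\\O(\theta_i)&\Id-\theta_i|\n V|\,\mathrm{diag}(1,1,3)\end{pmatrix}+O(\epsilon_i).$$
For a large fixed $C_1$, it has norm at most $1+C\epsilon_i$ with respect to $\max\{C_1|\dot\xi_1|,|\dot\xi_2|\}$. So all products of consecutive Jacobians are bounded.

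The second derivatives of one step are $O(\epsilon_i)$ in the first component and $O(\theta_i)$ in the second. The former are summable, and the latter are absorbed by the contraction in $\xi_2$. Thus, for large $C_2$, the quantity $\max\{C_1|\ddot\xi_1|,|\ddot\xi_2|,C_2\}$ also grows by a factor at most $1+C\epsilon_i$ at each step. Each of the remaining steps, at most $n$ in number, is $O(1/n)$-close to the identity in $C^2$. This proves the claim.

\emph{Step d: matching.} Build half chains from both ends of $\gamma$, with $\lfloor N/2\rfloor$ and $\lceil N/2\rceil$ beads. By \eqref{eq:dF}, they form a critical point of $F$ if they end at the same point, with opposite normals and equal forces. These are six equations for the parameters $(q,\tau,\tilde q,\tilde\tau)$. By Step c they converge in $C^1$ to
$$\Gamma_q(\tau)=\Gamma_{\tilde q}(\tilde\tau),\qquad\tau\dot\Gamma_q(\tau)=-\tilde\tau\dot\Gamma_{\tilde q}(\tilde\tau).$$
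The two halves of $\gamma$ solve this system.

Consider a vector in the kernel of its linearization. Taking norms in the second equation shows that $\tau$ and $\tilde\tau$ have the same variation. The variations of the two halves then join to an infinitesimal variation of $\gamma$ through brake orbits. By nondegeneracy, $q$ and $\tilde q$ do not vary. The first equation now says that $\tau$ and $\tilde\tau$ have opposite variations, so the vector is zero.

For large $N$ we therefore obtain a critical chain $c_0$, at which the matching equations are uniformly nondegenerate. Its radii lie between $cN^{-1}$ and $CN^{-2/3}$. By Steps b and c, the $\ell_i$ are comparable to $N^2$ and differ by a factor less than $1.2$. So $c_0$ is admissible, with $1.05L=\min\ell_i$.

The linearization of $dF=0$, with an arbitrary right hand side, is solved by the same shooting. Each bead is solved for with bounds polynomial in $N$, the products of the Jacobians are bounded, and the final $6\times6$ system is uniformly invertible. Hence $(d^2F(c_0))^{-1}=\tO(1)$.

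The directions $e_i$ converge uniformly to the tangent of $\gamma$, and consecutive radii are comparable. So $c_0$ is separated if $\gamma$ is injective. Proposition \ref{pro:nondeg} now yields $\Sigma_N$. Its area is $O(\sum r_i^2)=o(1)$. Finally $V(x_i)r_i^2=\kappa_i(1+O(\theta_i))$ and $2N\sqrt{\kappa_n}\to|\gamma|_V$. By Lemma \ref{lem:bead}(iii) and Proposition \ref{pro:E}(ii),
$$\cE(\Sigma_N)=4\pi N-\frac{|\gamma|_V^2}{4N}+o(1/N),$$
which is the stated expansion. \hfill$\square$

\subsection{Proof of Theorem \ref{thm1}}

Let $\lambda=0$. By the implicit function theorem, the existence of an injective nondegenerate brake orbit is an open condition on $g$. By Theorem \ref{thm3}, it suffices to show that it is dense. We use conformal changes $e^{2\phi}g$, whose scalar curvature is $e^{-2\phi}(\Scal-4\Delta\phi-2|\n\phi|^2)$.

The linearized change of $\Scal$ at any given point is arbitrary. By parametric transversality, we may thus assume that $0$ is a regular value of $\Scal$. A theorem of Bolotin \cite{Bol} (see also \cite{GZ}) states that a compact component of $\{V\ge0\}$, with nonempty boundary on which $\n V\ne0$, contains a brake orbit $\gamma$. By uniqueness and time reversal, the endpoints of $\gamma$ are distinct, and at a self-intersection the tangent lines are distinct. In particular there are finitely many self-intersections.

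Let $(s,\xi)$ be Fermi coordinates along an embedded arc in $\{V>0\}$. The arc is a trajectory exactly when its curvature vector is $\n^\perp V/2V$. A suitably cut off function $\phi=|\xi|^2\beta(s)\cdot\xi$ preserves the 2-jet of $g$ along the arc, and changes $\n^\perp\Scal$ by $-32\beta$.

Near each crossing, replace the branches of $\gamma$ by nearby disjoint trajectories; this is possible in dimension three. Reconnect them to $\gamma$ along short arcs away from the crossings. A small $\phi$ as above turns these arcs into trajectories. So we may assume that $\gamma$ is injective.

The orbit is a critical point of the action $\int_0^T(\frac12|\dot\gamma|^2+\Scal(\gamma))\,dt$, with free endpoints and free $T$. It is nondegenerate exactly when the Hessian of this action, a Fredholm quadratic form, has trivial kernel. Take $\phi=\epsilon\beta(s)|\xi|^4$ along an interior arc, with $\beta\ge0$ and $\beta\not\equiv0$. This preserves $\gamma$, and adds $-128\,\epsilon\int\beta|Y^\perp|^2dt$ to the Hessian, where $Y$ is the variation field.

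The added form is definite on the kernel. Indeed, a solution of the linearization of \eqref{eq:Newton} which is tangent to $\gamma$ along an arc is a constant multiple of $\dot\gamma$, by the energy relation. It vanishes at $t=0$, so the initial point does not vary. Then $T$ does not vary either, since $\ddot\gamma(T)\ne0$. By first order perturbation theory, the kernel is trivial for small $\epsilon\ne0$. \hfill$\square$

\subsection{Proof of Theorem \ref{thm2}}

Closed geodesics may be degenerate, and the beads can almost slide along them. We therefore replace Proposition \ref{pro:nondeg} by a variational argument in the style of Conley and Zehnder \cite{CZ}. It only uses $V>0$, so it applies to every $\lambda<\frac13\min\Scal$.

\begin{lem}\label{lem:top}
Let $Y=\{c_1\le\cA\le c_2\}$ be compact, where $c_1,c_2$ are regular values of a $C^2$ function $\cA$. Assume $H_*(Y,\{\cA=c_1\};\Z_2)\ne0$. Let $D^\pm$ be products of closed euclidean balls. Let $\Phi\in C^1(Y\times D^+\times D^-)$ equal $\cA$ near $\p Y$. Then there is a point at which $d_y\Phi=0$, and at which $\Phi$ satisfies the first order conditions for a minimum over $D^+$ and for a maximum over $D^-$.
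\end{lem}

\begin{proof}
Suppose not. Then at every point there is a vector which decreases $\Phi$, points strictly inwards along $\{\cA=c_2\}$ and the faces of $D^+$, and points strictly outwards along $\{\cA=c_1\}$ and the faces of $D^-$. These conditions are open and convex, so there is a vector field with the same properties. Its flow retracts $Y\times D^+\times D^-$ onto the union of the outward faces. By the K\"unneth formula, the homology of this pair is a shift of $H_*(Y,\{\cA=c_1\};\Z_2)$. This is a contradiction.
\end{proof}

\emph{Step a: the discrete action.} Let $y,y'$ be at small distance $2s$, with midpoint $y_0$. We seek a balanced bead with these marked points. Write $x=\exp_{y_0}(s\hat x)$. Take as unknowns the numbers $f_j/s^2$ and the component $\hat x^\perp$ of $\hat x$ orthogonal to the segment.

After division by $s^2$, the system \eqref{eq:bal} has at $s=0$ the nondegenerate solution $\hat x^\perp=0$, $f_j/s^2=V(y_0)$. So there is a balanced bead with $\hat x=O(s)$ and $r=s+O(s^3)$. It is a critical point of the energy in $(x,r)$, and the inverse Hessian is bounded by a power of $1/s$. We write its energy as $4\pi-\frac14\mathcal L(y,y')$.

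Let $d_V$ be the distance of $Vg$. By Lemma \ref{lem:bead}(iii), $\mathcal L-d_V^2$ is $s^4$ times a smooth function of $y_0$, $s$ and the direction. In particular $\mathcal L$ is $C^3$ up to the diagonal. On closed polygons with short sides define
$$\cA(y)=N\sum_{i\in\Z/N}\mathcal L(y_{i-1},y_i).$$

Suppose $\cA$ is bounded. Then the side lengths $d_i$ are $O(N^{-1/2})$, and
$$\cA=(1+O(1/N))\,N\sum d_V(y_{i-1},y_i)^2 .$$
Suppose in addition that $|d\cA|\le N^{-2}$. Traverse each side, as a geodesic of $Vg$, in time $1/N$. The jumps of the velocity add up to $O(N\sum d_i^3+1/N)=o(1)$. So such polygons subconverge in $W^{1,\infty}$ to a closed geodesic of $Vg$ with energy $\lim\cA$.

\emph{Step b: choice of the levels.} Let $\Lambda^c$ be the space of loops in $(M,Vg)$ with $\int_0^1|\dot\gamma|^2\le c$. We use the following classical facts \cite{Kli,Mil}.
\begin{itemize}
\item For large $N$, the polygons with $N\sum d_V^2\le c$ form a deformation retract of $\Lambda^c$.
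\item The homotopy type of $\Lambda^c$ changes only at critical values. These form a closed set, which has measure zero by Sard's theorem on the polygons.
\item For small $c>0$, $\Lambda^c$ retracts onto the constant loops.
\end{itemize}
Moreover $H_*(\Lambda^\infty,\Lambda^0;\Z_2)\ne0$. This holds in degree $0$ if $\pi_1(M)\ne0$. Otherwise $M$ is a homotopy sphere, and it holds in degree $2$ by the Hurewicz theorem.

By the exact sequence of a triple, there are regular values $0<c_1<c_2\le1.2\,c_1$ with $H_*(\Lambda^{c_2},\Lambda^{c_1};\Z_2)\ne0$. The sublevel sets of $\cA$ at $c_j$ lie between those of $N\sum d_V^2$ at $c_j\pm o(1)$. Hence $Y=\{c_1\le\cA\le c_2\}$ satisfies the hypothesis of Lemma \ref{lem:top} for large $N$.

Define $L$ by $1.05L=8\pi N^2/c_2$, and let $Y_0=\{y\in Y:|d\cA|\le\ve^{1/5}\}$. By Step a, $Y_0$ does not meet $\p Y$. Its polygons have angles $o(1)$ and sides of $Vg$-length $(1+o(1))\sqrt{\cA}/N$. For $y\in Y_0$, the chain $c(y)$ of balanced beads therefore has $\ell_i=(1+o(1))8\pi N^2/\cA$. It is admissible, and $F(c(y))=4\pi N-\cA/4N$.

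\emph{Step c: the function $\Phi$.} We fix a global orthonormal frame, which exists on an orientable 3-manifold. Using it, take coordinates $\xi\in\R^{4N}$ for the centres and radii, with origin at $c(y)$. Let $P^\pm(y)$ be the projections onto the positive and negative spaces of $\p^2_\xi F$ at $\xi=0$. Their derivatives are $\tO(1)$.

To work on a product we add redundant variables. Take $\xi^\pm\in\R^{4N}$ with $|\xi^\pm|\le\ve^{1/4}$. Let $c$ be the chain with contact points $y$ and $\xi=P^+\xi^++P^-\xi^-$. Take $\hat\zeta_i\in\R^6$ with $|\hat\zeta_i|\le\zeta_*$, and let $\zeta_i$ be its projection onto $n_i^\perp\times n_i^\perp$, where $n_i$ refers to $\Pi(c)$. With $\delta_i$ as in \eqref{eq:box}, put
$$G=F(c)-F(c(y))+R(\Pi(c),\zeta,\delta)+|P^-\xi^+|^2-|P^+\xi^-|^2+\sum_i|\hat\zeta_i-\zeta_i|^2 .$$
By Proposition \ref{pro:E}, $|G|+|d_yG|=\tO(\ve^{1/2})$.

Let $\chi$ equal $1$ on $[0,\frac12]$ and vanish on $[\frac34,\infty)$. We apply Lemma \ref{lem:top} to
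$$\Phi=\cA-4N\chi(\ve^{-1/5}|d\cA|)\,G,$$
with $(\xi^-,\delta)\in D^+$ and $(\xi^+,\hat\zeta)\in D^-$. At the resulting point $|d\cA|=\tO(\ve^{0.3})$, so $\chi=1$ nearby. There $G$ satisfies the first order conditions for a minimum in $(\xi^+,\hat\zeta)$ and for a maximum in $(\xi^-,\delta)$.

\emph{Step d: the point is interior.} If $|\xi^\pm|=\ve^{1/4}$, then
$$\pm\xi^\pm\cdot\p_{\xi^\pm}G\ge L^{-C}\ve^{1/2}-\tO(\ve^{3/4})>0,$$
which violates the first order conditions. So $\p_{\xi^\pm}G=0$, and in particular $P^\mp\xi^\pm=0$. The condition in $\hat\zeta_i$ forces $\hat\zeta_i=\zeta_i$. The redundant terms thus vanish to second order, and $c$ is critical for $F+R\circ\Pi$. By Lemma \ref{lem:tub}, $c=t\in\cT$ and $d_tE=0$.

By \eqref{eq:Ede} and \eqref{eq:h}, $\p_\delta E<0$ at $\delta=\ve$, because $|B_\pm|^2=O(\ve^{1.02})$. Likewise $\p_\delta E>0$ at $\delta=\ve^{1.4}$. Both signs violate the condition for a maximum. So $\p_\delta E=0$ at every neck.

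Suppose that $|\zeta_i|=\zeta_*$. Then \eqref{eq:AB} and \eqref{eq:Ede} give $\delta_i\ge c\zeta_*^2/L^2$, and hence $L_i\le1.03L$. By \eqref{eq:m}, \eqref{eq:AB}, \eqref{eq:Eom} and \eqref{eq:Eeta},
\begin{align*}
\frac1{2\pi}\,\zeta_i\cdot\p_{\zeta_i}E&=\frac{|m_+|^2+|m_-|^2}{L_i}-\frac{|m_++m_-|^2}{2\ell_i}+o(\zeta_*^2/L)\\
&\ge\Big(\frac1{L_i}-\frac1{\ell_i}\Big)(|m_+|^2+|m_-|^2)+o(\zeta_*^2/L)>0 .
\end{align*}
This violates the condition for a minimum.

Therefore $dE=0$, and Proposition \ref{pro:E}(i) gives a torus solving \eqref{eq:W}. Its energy is $4\pi N-\cA/4N+\tO(\ve^{1/2})$ and its area is $O(1/N)$. The convergence follows from Step a. \hfill$\square$

\subsection{Proof of Theorem \ref{thm4}}

Let $\lambda_0=\frac13\Scal(\bar p)$ and $\mathsf A=-\n^2V(\bar p)$. A bead with one marked point and $f_1=0$ has energy $4\pi-V(x)r^2+r^4Q(x,r,p_1,\lambda)$, with $Q$ smooth.

The number $Q_0=Q(\bar p,0,p_1,\lambda_0)$ does not depend on $p_1$. Indeed $p_1$ enters only through the complement $\{\int\psi_ku=0\}$ of the kernel of $\Delta(\Delta+2)$. At $(\bar p,\lambda_0)$, the coefficient of $r^2$ in $d\cE_{x,r}(0)$ annihilates this kernel: it annihilates the constants because $V=0$, and the coordinate functions by parity. So the minimum of the quadratic part of the energy is the same on every complement.

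Let $\alpha>0$ be a simple eigenvalue of $\mathsf A$, with unit eigenvector $e$. Put $v=\alpha+2Q_0$, and choose $\lambda$ so that $V(\bar p)=vs^2$. For an open chain of two beads write
$$x_j=\exp_{\bar p}(s\hat x_j),\qquad r_j=s\hat r_j,\qquad y=\exp_{\bar p}(s\hat y),\qquad\vp_j=s^3\hat\vp_j .$$
The rescaled equations $dF=0$, together with the relations $\sigma_j=I$, are smooth in $s$. At $s=0$ they are the equations for the critical points of
$$\sum_{j=1,2}\Big[\big(\tfrac12\mathsf A\hat x_j\cdot\hat x_j-v\big)\hat r_j^2+Q_0\hat r_j^4+\hat\vp_j\big(\hat r_j-|\hat y-\hat x_j|\big)\Big].$$
One critical point is $\hat x_1=-\hat x_2=e$, $\hat r_j=1$, $\hat y=0$, $\hat\vp_j=\alpha$.

We check that it is nondegenerate. In the directions orthogonal to $e$, eliminating $\hat y$ leaves the blocks $\mathsf A$ and $\mathsf A-\alpha$ on $e^\perp$, which are invertible. Along $e$, the constraints give $\hat x_j=(\hat y\pm\hat r_j)e$. The Hessian in $(\hat r_1,\hat r_2,\hat y)$ then splits, up to positive factors, into
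$$4\alpha+8Q_0\qquad\text{and}\qquad\begin{pmatrix}4\alpha+8Q_0&3\alpha\\3\alpha&\alpha\end{pmatrix}.$$
It is degenerate only if $\alpha=-2Q_0$ or $\alpha=\frac85Q_0$. At most one of these two numbers is positive, and by hypothesis we have two choices of $\alpha$.

With a good choice, the implicit function theorem gives a critical chain for every small $s$. Its inverse Hessian is bounded by a power of $1/s$. It has $\ell_1=(1+o(1))2\pi/(\alpha s^4)$, so it is admissible with $L=\ell_1/1.2$. Proposition \ref{pro:nondeg} yields the embedded sphere $\Sigma_s$. We have $\cE(\Sigma_s)=8\pi+O(s^4)$ and $\Area(\Sigma_s)=(8\pi+o(1))s^2$, which gives the expansion of $W$. \hfill$\square$

\appendix
\section{The linearized Willmore operator on the catenoid}\label{app}

Parametrize the unit catenoid by $(\cosh s\,e^{i\vartheta},s)$. Its Jacobi operator is
$$J=\cosh^{-2}s\,\big(\p_s^2+\p_\vartheta^2+2\cosh^{-2}s\big).$$
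Since $H=0$, the linearization of $\cW_0$ is $\frac12J^2$. With $Z$ as in Subsection \ref{ss:solve}, the second variation of $W$ along $vZ$ is $Q(v)=\frac12\int|J(v\la Z,\nu\ra)|^2$.

Let $v_1,\dots,v_6$ be the Jacobi fields given by the translations, the dilation and the two rotations which move the axis. Fix a nonzero rotationally symmetric cutoff function $\chi\ge0$ supported in $\{\rho<2\}$. The Gram matrix $\int\chi v_jv_k$ is invertible.

\begin{lem}\label{lem:cat}
There is $c>0$ such that
$$Q(v)\ge c\Big(\|v\|^2_{H^2(\{\rho<4\})}+\sum_\pm\int_{\{\rho>3\}}|\n^2v|^2\,dz\Big)$$
whenever the right hand side is finite and $\int\chi v_jv=0$ for $j=1,\dots,6$.
\end{lem}

\begin{proof}
Denote the bracket by $\|v\|^2$. As in \eqref{eq:hardy}, the mean of $|\n v|^2+\rho^{-2}v^2$ on the ring of radius $\rho\ge3$ is at most $C\|v\|^2\log\rho$. On the ends $J\la Z,\nu\ra=0$, so
$$J(v\la Z,\nu\ra)=\Delta v+O(\rho^{-2})\n^2v+O(\rho^{-3})\n v .$$
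On $\R^2$ we have $\int|\n^2u|^2=\int|\Delta u|^2$ whenever $\n^2u\in L^2$. Together with interior estimates, this gives
$$\|v\|^2\le CQ(v)+C\|v\|^2_{H^1(\{\rho<\rho_1\})}$$
for some $\rho_1$. By Rellich's theorem, it remains to show that $Q(v)=0$ implies $v=0$.

If $Q(v)=0$, then $v\la Z,\nu\ra$ is a Jacobi field growing more slowly than $\rho^2$. In the Fourier mode $k$ with $|k|\ge2$, the Jacobi fields are spanned by $(k\mp\tanh s)e^{\pm ks}$. Every nonzero combination of these grows like $\rho^{|k|}$ on one end. So only the modes $0,\pm1$ occur. They form a six-dimensional space, which is spanned by $v_1,\dots,v_6$. The six conditions then give $v=0$.
\end{proof}

\end{document}
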